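\documentclass[10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cnv}{\,\lrcorner\,}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}
\numberwithin{equation}{section}

\title{The formal principle for holomorphic Lagrangian submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

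\begin{document}

\begin{abstract}
A compact submanifold of a complex manifold satisfies the formal principle
if its formal neighbourhood determines the germ of the ambient manifold.
We prove that the formal principle and its symplectic version hold for a compact
K\"ahler Lagrangian submanifold whose normal bundle is globally generated.
This establishes Hirschowitz's conjecture for K\"ahler Lagrangian submanifolds.
The same conclusions hold for K\"ahler Lagrangian submanifolds that are of general type
or have zero first Chern class, and for all non-uniruled projective Lagrangian surfaces.
Both fail for a ruled surface. We also show that every formal map
along a submanifold with non-pseudoeffective conormal bundle is convergent.
\end{abstract}

\maketitle

{\small
\tableofcontents
}

\section{Introduction}

Let $Y$ be a compact submanifold of a complex manifold $X$. One says that $Y$
satisfies the formal principle if any other embedding of $Y$ with the same formal
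neighbourhood is biholomorphic to the given one near $Y$. This is known when the
normal bundle is negative, by Grauert \cite{Gra}, and when it is sufficiently positive,
by the work of Griffiths \cite{Gri}, Commichau--Grauert \cite{CG}, Hirschowitz \cite{Hi}
and Steinbiss \cite{St}. Arnold \cite{Arn} has shown that it can fail for an elliptic
curve with flat normal bundle. Hirschowitz conjectured that the formal principle holds
when the normal bundle is globally generated and the deformations of $Y$ in $X$ are
unobstructed. Under these assumptions Hwang \cite{Hw} proved it for a general
deformation of $Y$. His theorem says nothing about a given member of the family.

We study this problem for a Lagrangian submanifold $L$ of a holomorphic symplectic
manifold $(X,\Omega)$. In real symplectic geometry a neighbourhood of $L$ is always
isomorphic to a neighbourhood of the zero section in $T^*L$. In the holomorphic category
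there are obstructions of finite order, and one may ask if they are the only ones.
More generally, are two formally symplectomorphic neighbourhoods of $L$
symplectomorphic? The case when $L$ can be contracted to a point was treated by
Amerik and Verbitsky \cite{AV}. In general the normal bundle $\Omega^1_L$
is neither positive nor negative, as one sees already when $L$ is a K3 surface.

Our main result is Theorem \ref{thm_main}. It applies when $L$ is K\"ahler and, up to a
finite \'etale cover, is a principal torus bundle over a manifold whose tangent bundle is
not pseudoeffective. Either the torus or the base may be a point. We show that every
formal map defined along such $L$ can be approximated to any order by holomorphic
maps. This implies the formal principle, both for complex and for symplectic
neighbourhoods. The manifold $X$ is not assumed to be compact or K\"ahler.

As a first consequence we obtain Hirschowitz's conjecture for all K\"ahler Lagrangian
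submanifolds, with no genericity assumption, see Corollary \ref{cor_Hir}.
Next, we treat submanifolds of general type and those with $c_1=0$, see
Corollary \ref{cor_CY}. These may have no deformations in $X$ at all.
In section \ref{sec_surf} we consider projective Lagrangian surfaces. The formal principle
holds for all of them that are not uniruled. On the other hand, we construct a
neighbourhood of a ruled surface that is formally symplectomorphic to the cotangent bundle, but not
biholomorphic to it. So the answer to the question above is negative in general.
We leave open the case of non-uniruled submanifolds of dimension at least three that
do not satisfy the hypothesis of Theorem \ref{thm_main}.

The proof has two parts. In section \ref{sec_approx} we establish an approximation
theorem for a submanifold that lies in a fibre of a submersion and has
non-pseudoeffective conormal bundle in that fibre. This part does not involve symplectic
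geometry. It includes a convergence theorem, Corollary \ref{cor_conv}, which needs neither
a curvature assumption nor deformations of the submanifold. A positivity condition of the same kind was used by
Chen \cite{Ch} for the algebraicity of formal subschemes of projective varieties.
In section \ref{sec_action} we construct the required submersion near a
Lagrangian submanifold. Its components are the action variables of a fibration into isotropic tori.

\section{Formal neighbourhoods}

\subsection{The approximation property}

All submanifolds are assumed to be connected. For a compact submanifold $Y\subset X$ we
denote by $\II$ its ideal sheaf and by $\widehat X$ the formal completion of $X$ along $Y$.
A formal map is a morphism from $\widehat X$ to a complex manifold. Locally it is given by
power series in the normal coordinates, with coefficients holomorphic on an open subset of $Y$.
We shrink $X$ around $Y$ whenever necessary.

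\begin{defn}
The pair $(X,Y)$ has the approximation property if for every holomorphic submersion $M\to X$,
every formal section $\hat\sigma\colon \widehat X\to M$ and every $l>0$ there exists a holomorphic
section $\sigma$ on a neighbourhood of $Y$ with $\sigma\equiv\hat\sigma$ modulo $\II^l$.
\end{defn}

The second part of the next lemma uses Moser's method \cite{Mo}. For holomorphic symplectic forms
this method meets an obstruction in $H^1(X,\OO_X)$, see Soldatenkov and Verbitsky \cite{SV}.
This group usually does not vanish in our situation. We remove the obstruction by approximating
a generating function together with the map.

\begin{lem}\label{lem_Moser}
Assume that $(X,Y)$ has the approximation property. Let $Y'\subset X'$ be another compact
submanifold, $\hat\varphi\colon\widehat X\to\widehat X'$ an isomorphism and $l\ge 2$.
\begin{enumerate}
\item There is a biholomorphism $\varphi$ between neighbourhoods of $Y$ and $Y'$ with
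$\varphi\equiv\hat\varphi$ modulo $\II^l$.
\item Assume that $Y$ and $Y'$ are Lagrangian for holomorphic symplectic forms $\Omega$ and
$\Omega'$, and that $\hat\varphi^*\Omega'=\Omega$. Then one can choose $\varphi$ with
$\varphi^*\Omega'=\Omega$.
\end{enumerate}
\end{lem}
\begin{proof}
{\it (1)} Apply the definition to $M=X\times X'$. The resulting map is injective on $Y$ and has
invertible differential along $Y$, so it is biholomorphic near $Y$.

{\it (2)} Identify $Y'$ with $Y$ by $\hat\varphi$ and cover $Y$ by small open sets $U_i$.
By the relative Poincar\'e lemma, near $U_i$ we have $\Omega=d\theta_i$, where $\theta_i$ is
holomorphic and pulls back to zero on $Y$. Then $\theta_j-\theta_i=dk_{ij}$ for unique
functions $k_{ij}$ vanishing on $Y$, and by uniqueness they form a cocycle.
Define $\theta'_i$ and $k'_{ij}$ on $X'$ in the same way.

Let $M$ be the principal $\bbC$-bundle over a neighbourhood of the diagonal $Y\subset X\times X'$
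with fibre coordinates $r_i$ related by $r_j-r_i=k'_{ij}-k_{ij}$. The 1-form
$\lambda=dr_i+\theta_i-\theta'_i$ is globally defined on $M$, and $d\lambda=\Omega-\Omega'$.
The closed formal 1-form $\hat\varphi^*\theta'_i-\theta_i$ has a unique primitive $\hat r_i$
vanishing on $Y$. By uniqueness, $(\hat\varphi,\hat r_i)$ define a formal section $\hat\sigma$
of $M\to X$, and $\hat\sigma^*\lambda=0$.

Choose a holomorphic section $\sigma=(\psi,r_i)$ congruent to $\hat\sigma$ modulo $\II^{l+1}$.
The holomorphic 1-form $\alpha=\sigma^*\lambda$ has coefficients in $\II^l$, and
$\psi^*\Omega'=\Omega-d\alpha$. The forms $\Omega_s=\Omega-s\,d\alpha$, $s\in[0,1]$, are symplectic
near $Y$. Define holomorphic vector fields by $\eta_s\cnv\Omega_s=\alpha$. They have coefficients in $\II^l$, so
their flow $\chi_s$ exists near $Y$ for all $s\in[0,1]$ and is the identity modulo $\II^l$.
We have $\frac{d}{ds}\chi_s^*\Omega_s=\chi_s^*(d\alpha-d\alpha)=0$, and we set $\varphi=\psi\circ\chi_1$.
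\end{proof}

\subsection{Concave bundles}

Let $V$ be a holomorphic vector bundle on a compact connected complex manifold $Y$.
Denote by $V^\circ$ the complement of the zero section and by $\bbP(V)$ the bundle of lines in $V$.
We call a function $\psi\colon V^\circ\to[-\infty,\infty)$ {\it homogeneous} if
$\psi(\zeta v)=\psi(v)+\log|\zeta|$ for all $\zeta\in\bbC^*$.
Recall that $V^*$ is pseudoeffective if the line bundle $\OO(1)$ on $\bbP(V)$ is pseudoeffective.
Equivalently, $V^\circ$ carries a homogeneous plurisubharmonic function $\psi\not\equiv-\infty$.

\begin{defn}
The bundle $V$ is concave if $V^*$ is not pseudoeffective. The zero bundle is considered concave.
\end{defn}

If $V$ is concave, then $H^0(Y,S^kV^*)=0$ for $k>0$, because a non-zero section $s$ would give
the function $\frac1k\log|s|$. Concavity is preserved and reflected by pull-back under a finite
\'etale cover or under the projection of a principal torus bundle. In the first case a function $\psi$ descends by taking the
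maximum over the sheets. In the second case it is constant along the tori.

Fix a Riemannian metric on $Y$ and a number $\delta>0$ so small that every subset of diameter
less than $\delta$ lies in one of finitely many charts over which $V$ is trivial.
A {\it small disc} is a map $d$ to $V^\circ$, holomorphic near the closed unit disc, whose
projection to $Y$ has diameter less than $\delta$. We write $\psi[d]$ for the mean value of
$\psi\circ d$ on the unit circle. The proof below uses the iterative construction of plurisubharmonic
envelopes, as in \cite{BS}.

\begin{lem}\label{lem_disc}
Let $V$ be concave. There exist $c>0$ and a continuous homogeneous function
$\chi\colon V^\circ\to\bbR$ such that every $v\in V^\circ$ is the centre of a small disc $d$ with
$\chi[d]\le\chi(v)-c$.
\end{lem}
\begin{proof}
For an upper semicontinuous homogeneous function $\psi$, let $T\psi(v)$ be the infimum of $\psi[d]$
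over all small discs centred at $v$. The function $T\psi$ is homogeneous. It is upper
semicontinuous, since a small disc can be translated in a chart. The operator $T$ is monotone, satisfies
$T\psi\le\psi$, and commutes with adding constants and with decreasing limits.

Let $\psi_0$ be the logarithm of a Hermitian norm and $\psi_j=T^j\psi_0$. The decreasing limit of
$\psi_j$ satisfies the sub-mean value inequality on all small discs. It is therefore plurisubharmonic,
hence identically $-\infty$. By compactness of $\bbP(V)$ we have $\psi_m<\psi_0-1$ for some $m$.

Put $\eta_m=\psi_0-1$. Assume that for some $j\ge2$ we have a continuous homogeneous function
$\eta_j>\psi_j=T\psi_{j-1}$. Write $\psi_{j-1}$ as a strictly decreasing limit of continuous homogeneous
functions. By compactness one of them, which we call $\eta_{j-1}$, satisfies $T\eta_{j-1}<\eta_j$.
Finally, put $\eta_0=\psi_0$. Then $T\eta_j<\eta_{j+1}$ for $0\le j<m$.
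Define $\chi=\min_{0\le j<m}(\eta_j+j/m)$. Since $\eta_m+1=\eta_0$, we get
$$
T\chi\le\min_{0\le j<m}(\eta_{j+1}+j/m)=\chi-1/m,
$$
and we can take $c=1/(2m)$.
\end{proof}

Let $\rho=e^\chi$, extended by zero to the zero section. For an open subset $U\subset Y$ put
$V(U,r)=\{v\in V|_U : \rho(v)<r\}$. Let $U^\delta$ be the set of points at distance more than
$\delta$ from $Y\setminus U$. The following is a form of pseudoconcavity in the sense of Andreotti \cite{An}.

\begin{lem}\label{lem_ext}
Every square integrable holomorphic function $f$ on $V(U,1)$ determines a holomorphic function on
$V(U^{2\delta},e^{c/2})$ that agrees with $f$ on the common domain. On any compact subset this extension is bounded by a
constant times $\|f\|_{L^2}$.
\end{lem}
\begin{proof}
The set $V(U^\delta,e^{-c/2})$ is relatively compact in $V(U,1)$, so $|f|\le C\|f\|_{L^2}$ on it.
Write $f=\sum f_k$, where $f_k$ is a homogeneous polynomial of degree $k$ along the fibres.
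Cauchy's inequalities give $|f_k|\le C\|f\|_{L^2}\,e^{ck/2}\rho^k$ over $U^\delta$.
A small disc centred over $U^{2\delta}$ lies over $U^\delta$. Applying the sub-mean value inequality to
$\log|f_k|$ on the discs of Lemma \ref{lem_disc}, we get
$|f_k|\le C\|f\|_{L^2}\,e^{-ck/2}\rho^k$ over $U^{2\delta}$. It remains to sum the series.
\end{proof}

\subsection{The approximation theorem}\label{sec_approx}

We recall the equivariant version of Artin's theorem \cite{Art}, due to Bierstone and Milman.

\begin{thm}[\cite{BM}]\label{thm_BM}
Let a complex reductive group act linearly on $\bbC^a$ and $\bbC^b$. Let $f(x,y)=0$ be a finite system of
equations given by convergent power series on $\bbC^a\times\bbC^b$, and $\hat y(x)$ an equivariant
formal solution with $\hat y(0)=0$. Then for any $l$ there exists an equivariant convergent solution
congruent to $\hat y$ modulo $(x)^l$.
\end{thm}

\begin{thm}\label{thm_approx}
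Let $Y\subset X$ be a compact submanifold. Let $\widetilde X\to X$ be a finite \'etale Galois cover
with group $\Gamma$ such that the preimage $\widetilde Y$ of $Y$ is connected. Assume that there is a
holomorphic submersion $t\colon\widetilde X\to\bbC^g$, $g\ge0$, such that:
\begin{enumerate}
\item $t$ vanishes on $\widetilde Y$ and is equivariant for a linear action of $\Gamma$ on $\bbC^g$;
\item the normal bundle $V$ of $\widetilde Y$ in $t^{-1}(0)$ is concave.
\end{enumerate}
Then $(X,Y)$ has the approximation property.
\end{thm}
\begin{proof}
Let $\hat\sigma$ be a formal section of a submersion $M\to X$ of relative dimension $N$.
We pull both back to $\widetilde X$ and look for a $\Gamma$-equivariant approximation.

{\it Step 1.} We fix the charts. Cover $\widetilde Y$ by finitely many open sets $U_i$ such that near
the closure of each $U_i$ there are coordinates $(z,w,t)$ on $\widetilde X$ with $\widetilde Y=\{w=t=0\}$.
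Over each chart choose fibre coordinates on $M$ in which $\hat\sigma|_{\widetilde Y}$ is the zero section.
We take the sets $U_i$, the functions $z$, $w$ and the fibre coordinates to be lifted from $X$, so that
$\Gamma$ permutes the charts. A section is then a collection of $\bbC^N$-valued functions $u_i$ with
\begin{equation}\label{eqn_glue}
u_i(z,w,t)=h_{ij}\bigl(z,w,t,\,u_j(z_j(z,w,t),w_j(z,w,t),t)\bigr).
\end{equation}
Here $(z_j,w_j)$ is the coordinate change from chart $i$ to chart $j$, the maps $h_{ij}$ are holomorphic,
$w_j(z,0,0)=0$ and $h_{ij}(z,0,0,0)=0$. Denote by $\hat u_i$ the formal solution given by $\hat\sigma$.

Choose $\delta$ so small that the sets $U'_i=U_i^{3\delta}$ still cover $\widetilde Y$.
The bundle $V$ descends to a concave bundle on $Y$, so we may take the metric and the function
$\rho$ to be $\Gamma$-invariant. We identify $V|_{U_i}$ with $U_i\times\bbC^{\operatorname{rk}V}$ using $(z,w)$.

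{\it Step 2.} We rewrite (\ref{eqn_glue}) as an equation in a Hilbert space. Replace $(w,t)$ by
$(\varepsilon w,\varepsilon s)$ and regard $(\varepsilon,s)\in\bbC\times\bbC^g$ as parameters.
The coordinate changes become
$$
g_{ji}^{\varepsilon,s}(z,w)=\bigl(z_j(z,\varepsilon w,\varepsilon s),\ \varepsilon^{-1}w_j(z,\varepsilon w,\varepsilon s)\bigr).
$$
They are holomorphic in all variables for bounded $w$ and small $(\varepsilon,s)$, including $\varepsilon=0$.
The maps $g_{ji}^{0,0}$ are the transition maps of $V$.

Denote by $A^2$ the space of square integrable holomorphic functions, and let
$$
E=\bigoplus_i A^2\bigl(V(U_i,1)\bigr)^N,\qquad F=\bigoplus_{i,j}A^2\bigl(V(U_i\cap U'_j,1)\bigr)^N.
$$
In both cases we use the Lebesgue measure of chart $i$. For $u=(u_i)\in E$ define
$$
\Phi(u,\varepsilon,s)_{ij}=u_i-h_{ij}\bigl(z,\varepsilon w,\varepsilon s,\,u_j\circ g_{ji}^{\varepsilon,s}\bigr),
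$$
where $u_j$ is extended by Lemma \ref{lem_ext}. The closure of $V(U_i\cap U'_j,1)$ is a compact subset of
$V(U_j^{2\delta},e^{c/2})$. Hence for small $(u,\varepsilon,s)$ the second term is defined and uniformly
bounded, and its value at any point is holomorphic in $(u,\varepsilon,s)$.
So $\Phi$ is a holomorphic map from a neighbourhood of zero in $E\times\bbC^{1+g}$ to $F$, and $\Phi(0)=0$.

The derivative of $\Phi$ with respect to $u$ at the origin is $D=J-K$, where $J$ and $K$ come from
the two terms. We have $\|Ju\|\ge\|u\|$, because the sets $U'_j$ cover $\widetilde Y$.
The operator $K$ is compact by Lemma \ref{lem_ext} and Montel's theorem.
Therefore $D$ has closed image and finite-dimensional kernel $E_0$.

{\it Step 3.} We reduce to finitely many variables. Let $P$ be the orthogonal projection of $F$
onto the image of $D$. By the implicit function theorem, the equation $P\Phi=0$ is equivalent to
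$$
u=e+\vartheta(e,\varepsilon,s),\qquad e\in E_0,
$$
for a holomorphic germ $\vartheta$ with values in $E_0^\perp$. This equivalence also holds for formal
series in $(\varepsilon,s)$ without constant term. The scalar components of
$\Phi(e+\vartheta(e,\varepsilon,s),\varepsilon,s)$ generate an ideal in the noetherian ring of
holomorphic germs on $E_0\times\bbC^{1+g}$. So $\Phi=0$ reduces to a finite system of analytic equations for $e$.

The series $\hat u=(\hat u_i(z,\varepsilon w,\varepsilon s))$ in the variables $(\varepsilon,s)$ has no
constant term. Its coefficients are polynomial in $w$ and holomorphic near the closure of $U_i$, so they
belong to $E$. It solves $\Phi=0$, and its $E_0$-component $\hat e$ solves the finite system.

{\it Step 4.} We approximate $\hat e$ and undo the rescaling. Let $\zeta\in S^1$ act on $E$ and $F$ by
the substitution $w\mapsto\zeta w$, and on the parameters by
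$(\varepsilon,s)\mapsto(\zeta\varepsilon,\zeta^{-1}s)$. The group $\Gamma$ permutes the summands of $E$ and $F$ and acts
linearly on $s$. The actions of $S^1\times\Gamma$ on $E$ and $F$ are unitary, and $\Phi$ and
$\hat u$ are equivariant. Hence $P$, $\vartheta$ and $\hat e$ are equivariant as well.
On the finite-dimensional spaces $E_0$ and $\bbC^{1+g}$ the action extends to $\bbC^*\times\Gamma$.
By Theorem \ref{thm_BM} there is an equivariant convergent solution $e$ congruent to $\hat e$ modulo
$(\varepsilon,s)^{2l}$. It gives an equivariant convergent solution $u$ of $\Phi=0$, congruent to $\hat u$
modulo the same ideal.

By $S^1$-equivariance, the Taylor series of $u_i$ contains only the monomials $\varepsilon^kw^as^b$ with
$k=|a|+|b|$. Hence $u_i=\sigma_i(z,\varepsilon w,\varepsilon s)$, and fixing a small $\varepsilon\ne0$
we see that $\sigma_i$ is holomorphic near $U_i$. The functions $\sigma_i$ satisfy (\ref{eqn_glue}) near
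$U'_i\cap U'_j$. They define a $\Gamma$-equivariant section near $\widetilde Y$, which descends to a section
$\sigma$ near $Y$. A monomial of degree $k$ in $(w,t)$ has degree at most $2k$ in $(\varepsilon,s)$,
so $\sigma\equiv\hat\sigma$ modulo $\II^l$.
\end{proof}

For $g=0$ the approximation is exact.

\begin{cor}\label{cor_conv}
Let $Y\subset X$ be a compact submanifold whose conormal bundle is not pseudoeffective.
Then every formal map from $\widehat X$ to a complex manifold $X'$ converges.
\end{cor}
\begin{proof}
Let $V$ be the normal bundle, $\hat f$ a formal map and $G=\hat f^*T_{X'}|_Y$, with a Hermitian metric.
Take $\delta$ so small that $G$ is also trivial near the closures of the charts.
For a section $s$ of $S^kV^*\otimes G$ let $m$ be the maximum of $|s(v)|/\rho(v)^k$.
The sub-mean value inequality on the discs of Lemma \ref{lem_disc} gives $m\le Ce^{-ck}m$, where $C$
compares the metric of $G$ with the trivializations and does not depend on $k$.
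Hence $H^0(Y,S^kV^*\otimes G)=0$ for all $k\ge k_0$, for some $k_0\ge1$.

By Theorem \ref{thm_approx} there is a holomorphic map $f\equiv\hat f$ modulo $\II^{k_0}$.
If two formal maps agree modulo $\II^k$, their difference modulo $\II^{k+1}$ is a section of
$S^kV^*\otimes G$. By induction, $\hat f$ is the completion of $f$.
\end{proof}

\subsection{Action variables}\label{sec_action}

Let $L$ be a compact K\"ahler Lagrangian submanifold of a holomorphic symplectic manifold
$(X,\Omega)$ of dimension $2n$. The form $\Omega$ identifies $\II/\II^2$ with $T_L$.
Assume that $\pi\colon L\to Z$ is a holomorphic principal bundle under a complex torus $A=\fa/\Lambda$ of
dimension $g$, and that $T_Z$ is not pseudoeffective. We view the elements of $\fa$ as vector fields on $L$.

We have $T_L=\pi^*\EE$, where $\EE$ is an extension of $T_Z$ by $\fa\otimes\OO_Z$.
Since $H^0(Z,S^jT_Z)=0$ for $j>0$, it follows that
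$$
H^0(L,S^kT_L)=H^0(Z,S^k\EE)=S^k\fa.
$$
The Leray spectral sequence gives an exact sequence
\begin{multline*}
0\to H^1(Z,S^k\EE)\to H^1(L,S^kT_L)\to H^1(A,\OO_A)\otimes S^k\fa\\
\to H^2(Z,S^k\EE)\to H^2(L,S^kT_L).
\end{multline*}
Since $L$ is K\"ahler and the monodromy of $\pi$ is trivial, the restriction
$H^1(L,\bbC)\to H^1(A,\bbC)$ is surjective. So is the map $H^1(A,\bbC)\to H^1(A,\OO_A)$.
We deduce two facts:
\begin{enumerate}
\item[(a)] $H^1(L,S^kT_L)$ is spanned by the images of $H^1(Z,S^k\EE)$ and $H^1(L,\bbC)\otimes S^k\fa$;
\item[(b)] the map $H^2(Z,S^k\EE)\to H^2(L,S^kT_L)$ is injective.
\end{enumerate}

\begin{thm}\label{thm_action}
In this setting, every element of $\fa=H^0(L,\II/\II^2)$ is the class of a holomorphic function
defined on a neighbourhood of $L$ and vanishing on $L$.
\end{thm}
\begin{proof}
{\it Step 1.} We describe $\widehat X$ by a torsor. Let $\GG$ be the sheaf on $L$ of formal
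symplectomorphisms of $T^*L$ that fix the zero section pointwise. Such an automorphism acts trivially on
the conormal bundle $T_L$. It is therefore unipotent, and its logarithm is the Hamiltonian vector field of a
unique formal function vanishing to second order on $L$. Thus
$$
\GG=\exp\prod_{k\ge2}S^kT_L .
$$
Let $\GG_k$ be the subgroup given by the functions of order at least $k$. Then
$\GG_k/\GG_{k+1}=S^kT_L$ is central in $\GG/\GG_{k+1}$. By the local Darboux theorem for a Lagrangian
submanifold, $\widehat X$ is obtained from the completion of $T^*L$ by twisting with a $\GG$-torsor $\PP$.

The $A$-invariant functions give a sheaf of groups $\HH=\exp\prod_{k\ge2}S^k\EE$ on $Z$, filtered in the same
way, with $\pi^{-1}\HH\subset\GG$. The elements of $\fa$, viewed as functions on $T^*L$, are the
Hamiltonians of the $A$-action. Hence $\fc=\prod_{k\ge2}S^k\fa$ is central in the Lie algebra of $\HH$.
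Given an $\HH$-torsor $\QQ$ on $Z$ and a torsor $h$ on $L$ under the constant sheaf $\fc$, we can therefore
multiply their cocycles and obtain a $\GG$-torsor $\PP(\QQ,h)$.

{\it Step 2.} We show that $\PP\simeq\PP(\QQ,h)$ for some $\QQ$ and $h$.
Assume that $\QQ$, $h$ and an isomorphism have been constructed modulo terms of order $k$.
The torsor $h$ lifts to the next order, since $\fc$ is the product of its graded pieces.
The obstruction to lifting $\QQ$ lies in $H^2(Z,S^k\EE)$. Its image in $H^2(L,S^kT_L)$ is the obstruction to
lifting $\PP/\GG_k$, which is zero. By (b) we can lift $\QQ$.
We now have two lifts of $\PP/\GG_k$, and they differ by a class in $H^1(L,S^kT_L)$.
By (a) we can change the lifts of $\QQ$ and $h$ so that this class vanishes, and then the isomorphism lifts too.
Passing to the limit we obtain the claim.

The functions in $\fa$ are fixed by $\HH$, so they define a global formal map $p\colon\widehat X\to\fa^*$.
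Let $U\subset Z$ be a ball over which $\pi$ and $\QQ$ are trivial. Along $\pi^{-1}(U)$ the formal symplectic
manifold $\widehat X$ is the product of the completion of $T^*U$ with a quotient by $\Lambda$ of the completion of
$T^*\fa=\fa\times\fa^*$. The symplectic form on the latter is $dp\wedge da$. With an appropriate sign convention for
the monodromy $h_\gamma\in\fc$ of $h$, an element $\gamma\in\Lambda$ acts by
\begin{equation}\label{eqn_model}
(a,p)\mapsto\Bigl(a+\frac{\partial I_\gamma}{\partial p},\,p\Bigr),\qquad
I_\gamma(p)=\langle\gamma,p\rangle+h_\gamma(p).
\end{equation}
The series $I_\gamma$ does not depend on $U$. It is a global formal function on $\widehat X$ whose class in
$\II/\II^2$ is $\gamma$. Since $\Lambda$ spans $\fa$, it is enough to prove that $I_\gamma$ converges.

{\it Step 3.} We express $dI_\gamma$ as a period. Let $F$ be a fibre of $\pi$ over a point of $U$.
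The projection to $\fa^*\times T^*U$ makes the completion of $X$ along $F$ a smooth family of isotropic tori over a formal
polydisc of dimension $2n-g$. In particular, the normal bundle of $F$ is trivial, and the Kodaira--Spencer
map of this family of submanifolds is an isomorphism onto $H^0(F,N_{F/X})$.
It follows that the Douady space \cite{Do} of $X$ is smooth at $[F]$ and that our family is the completion of the
universal one. The universal family maps isomorphically onto a neighbourhood of $F$. This
neighbourhood is therefore holomorphically fibred into tori over a polydisc $B$.
The fibres are isotropic, because the restriction of $\Omega$ to the fibres vanishes to infinite order along $F$.

For a tangent vector $\xi$ to $B$, contract $\Omega$ with local lifts of $\xi$ and restrict to the fibre.
Since the fibre is isotropic, the result is a well-defined holomorphic 1-form on it. Integrating
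over $\gamma$, we obtain a holomorphic 1-form $\beta_\gamma$ on $B$.
By (\ref{eqn_model}), the Taylor series of $\beta_\gamma$ is
$\sum_j(\partial I_\gamma/\partial p_j)\,dp_j=dI_\gamma$.
So there is a holomorphic function near $F$ that has the same expansion along $F$ as $I_\gamma$.
By the identity theorem, applied to the coefficients, their expansions along $L$ agree near $F$.
Since $F$ was arbitrary, $I_\gamma$ converges on a neighbourhood of $L$.
\end{proof}

\section{Applications}

Throughout this section $L$ is a compact K\"ahler Lagrangian submanifold of a holomorphic symplectic manifold $X$.

\subsection{The formal principle and Hirschowitz's conjecture}

\begin{thm}\label{thm_main}
Assume that a finite \'etale cover of $L$ is a holomorphic principal torus bundle over a manifold $Z$
whose tangent bundle is not pseudoeffective. We allow the torus or $Z$ to be a point.
Then $(X,L)$ has the approximation property. In particular, $L$ satisfies the formal principle, and every
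symplectic neighbourhood of $L$ that is formally symplectomorphic to $X$ is symplectomorphic to $X$ near $L$.
\end{thm}
\begin{proof}
By Stein factorization, a connected finite \'etale cover of a principal torus bundle over $Z$ is a
principal bundle under an isogenous torus over a finite \'etale cover of $Z$. We may therefore assume that the cover
$\widetilde L\to L$ is Galois, with group $\Gamma$. After shrinking $X$ to a tubular neighbourhood, it extends to
a cover $\widetilde X\to X$.

Consider the space of germs along $\widetilde L$ of holomorphic functions that vanish on $\widetilde L$.
By Theorem \ref{thm_action} it maps onto $\fa=H^0(\widetilde L,T_{\widetilde L})$.
This map is $\Gamma$-equivariant, so it has an equivariant linear splitting. The splitting is an equivariant
holomorphic map $t\colon\widetilde X\to\fa^*$ that vanishes on $\widetilde L$.
The torus acts freely, so $t$ is a submersion near $\widetilde L$. The normal bundle of $\widetilde L$ in $t^{-1}(0)$
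is the annihilator of $\fa$ in $\Omega^1_{\widetilde L}$. This is the pull-back of $\Omega^1_Z$, which is concave.
We conclude by Theorem \ref{thm_approx} and Lemma \ref{lem_Moser}.
\end{proof}

To apply the theorem we need the following known fact, see \cite{HP2}. We recall the argument.

\begin{lem}\label{lem_gt}
If $Z$ is a projective manifold of general type, then $T_Z$ is not pseudoeffective.
\end{lem}
\begin{proof}
Let $d=\dim Z$ and let $H$ be ample. If $T_Z$ is pseudoeffective, so is its restriction to a very general
complete intersection curve of large degree, and the restriction has non-negative maximal slope.
By the Mehta--Ramanathan theorem, there is a saturated subsheaf $\FF\subset T_Z$ of rank $r>0$ with
$c_1(\FF)\cdot H^{d-1}\ge0$. Since $K_Z$ is pseudoeffective, all torsion-free quotients of $\Omega^1_Z$ have
pseudoeffective determinant \cite{CP}. Hence $-c_1(\FF)$ is pseudoeffective, and so it is numerically trivial.
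The big line bundle $K_Z\otimes\det\FF$ embeds into $\Omega_Z^{d-r}$. This is impossible, since by
Bogomolov's theorem \cite{Bog} an invertible subsheaf of $\Omega^{d-r}_Z$ has Iitaka dimension at most $d-r$.
\end{proof}

\begin{cor}\label{cor_Hir}
If the normal bundle of $L$ is globally generated, then the conclusions of Theorem \ref{thm_main} hold.
\end{cor}
\begin{proof}
The bundle $\Omega^1_L$ is globally generated, so the Albanese map of $L$ is an immersion.
By Ueno's theorem \cite[Theorem 10.9]{Ue}, its image $W$ is invariant under a subtorus $A$ such that
$W/A$ is a projective variety of general type or a point. The normalization of $W$ is a principal $A$-bundle over
the normalization of $W/A$. The map from $L$ to the normalization of $W$ is finite, surjective and unramified, hence \'etale.
So both normalizations are smooth, and $L$ is a principal torus bundle over a projective manifold of general type or a point.
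Now use Lemma \ref{lem_gt}.
\end{proof}

\subsection{Submanifolds of general type and Calabi--Yau submanifolds}

For projective Calabi--Yau and irreducible symplectic manifolds the next lemma is due to H\"oring and Peternell
\cite{HP1}. We give a proof by the Hopf--Bony maximum principle, which applies to K\"ahler manifolds and to products.

\begin{lem}\label{lem_CY}
If $Z$ is a simply connected compact K\"ahler manifold with $c_1(Z)=0$, then $T_Z$ is not pseudoeffective.
\end{lem}
\begin{proof}
Choose a Ricci-flat K\"ahler metric and let $V=\Omega^1_Z$, with its Chern connection and curvature $R$.
The Levi form of $\log|v|$ on the horizontal space at $v\in V^\circ$ is a non-zero multiple of
$\langle R(\cdot,\bar\cdot)v,v\rangle$. Since the metric is Ricci-flat, its trace is zero.

Assume that $\psi\not\equiv-\infty$ is a homogeneous plurisubharmonic function on $V^\circ$.
The function $u=\psi-\log|v|$ descends to $\bbP(V)$, so it attains its maximum on a non-empty closed set
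$\Sigma\subset V^\circ$. If $f$ is smooth and $\psi-f$ has a finite local maximum at some point, then the Levi form of $f$
at that point is semipositive. Taking $f=\log|v|$, we see that
\begin{equation}\label{eqn_R}
\langle R(\cdot,\bar\cdot)v,v\rangle=0\quad\text{for all } v\in\Sigma.
\end{equation}

We claim that $\Sigma$ is invariant under parallel transport. Let $\{|x|\le r\}$ be a closed ball in a chart of $V^\circ$
that meets $\Sigma$ only at a boundary point $v_0$. By Bony's invariance theorem \cite[Th\'eor\`eme 2.1]{Bon}, it is enough
to show that the horizontal space at $v_0$ is tangent to the boundary of every such ball.
Suppose it is not. For large $\kappa$ the Levi form of $b=e^{-\kappa|x|^2}-e^{-\kappa r^2}$ has positive horizontal trace
on a small neighbourhood $O$ of $v_0$. For small $\epsilon>0$ the values of $u+\epsilon b$ on $\partial O$ are less than its value
at $v_0$, so this function has a local maximum in $O$. At that point the Levi form of $\log|v|-\epsilon b$
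is semipositive and has negative horizontal trace. This contradiction proves the claim.

By (\ref{eqn_R}) and the Ambrose--Singer theorem, $\langle\xi v,v\rangle=0$ for all $v\in\Sigma$ and all $\xi$ in the
holonomy algebra. The holonomy group is a product of groups $SU(m)$, $m\ge2$, and $Sp(m)$ acting on the summands of an
orthogonal decomposition of the fibre \cite{Be}. Each factor is transitive on the unit sphere of its summand.
So for a non-zero component $v_1$ of $v$ there is $\xi$ with $\xi v=iv_1$, a contradiction.
\end{proof}

\begin{cor}\label{cor_CY}
Assume that $L$ is of general type or that $c_1(L)=0$ in $H^2(L,\bbR)$. Then the conclusions of Theorem \ref{thm_main} hold.
If $L$ is of general type, or if $c_1(L)=0$ and $\pi_1(L)$ is finite, then every formal map along $L$ converges.
\end{cor}
\begin{proof}
A K\"ahler manifold of general type is projective, and Lemma \ref{lem_gt} applies to it.
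If $c_1(L)=0$, then by the decomposition theorem \cite{Be} a finite \'etale cover of $L$ is the product of a torus and
a manifold as in Lemma \ref{lem_CY}. The last statement follows from Corollary \ref{cor_conv}.
\end{proof}

\begin{rem}
In the presence of a torus one cannot expect convergence. If $L$ is a torus and $p$ is a linear coordinate on
the fibres of $T^*L$, then a divergent series in $p^2\bbC[[p]]$ generates a divergent formal symplectomorphism.
\end{rem}

\subsection{Lagrangian surfaces and a counterexample}\label{sec_surf}

\begin{cor}
If $L$ is a non-uniruled projective surface, then the conclusions of Theorem \ref{thm_main} hold.
\end{cor}
\begin{proof}
If $T_L$ is not pseudoeffective, take $Z=L$. Otherwise, by a theorem of Jia, Lee and Zhong \cite{JLZ},
a finite \'etale cover of $L$ is an abelian surface or the product of an elliptic curve and a curve of genus at least two.
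\end{proof}

For ruled surfaces the statement is false. As in Arnold's example \cite{Arn}, the reason is the presence of small divisors.

\begin{thm}
For every $n\ge2$ there exists a holomorphic symplectic manifold $X$ of dimension $2n$ with a projective Lagrangian
submanifold $L$ such that:
\begin{enumerate}
\item the completions of $X$ and $T^*L$ along $L$ are symplectomorphic;
\item the germs of $X$ and $T^*L$ along $L$ are not biholomorphic.
\end{enumerate}
For $n=2$ the submanifold $L$ is a ruled surface over an elliptic curve.
\end{thm}
\begin{proof}
{\it Step 1.} We construct two symplectomorphisms that are only formally conjugate.
Choose $\lambda$ with $|\lambda|=1$, not a root of unity, and an infinite set $S$ of integers $m\ge2$ along which
$|\lambda^{2m}-1|^{1/m}\to0$. Such $\lambda$ exist by Baire's theorem. Put
$$
g(x)=\sum_{m\in S}|\lambda^{2m}-1|^{1/2}x^{2m-1},\qquad
k(x)=\sum_{m\in S}\frac{|\lambda^{2m}-1|^{1/2}}{\lambda^{2m}-1}\,x^{2m-1}.
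$$
Then $g$ is entire, $k$ diverges and $\lambda k(\lambda x)-k(x)=g(x)$. Define
\begin{gather*}
f_0(x,y)=(\lambda x,\lambda^{-1}y),\qquad f_1(x,y)=\bigl(\lambda x,\lambda^{-1}(y-g(x))\bigr),\\
\chi(x,y)=(x,y+k(x)).
\end{gather*}
We have $\chi\circ f_1=f_0\circ\chi$. All three maps preserve $dx\wedge dy$ and commute with $-1$.
So $f_0$ and $f_1$ lift to symplectomorphisms of $T^*\bbP^1$, which is the blow-up of $\bbC^2/\{\pm1\}$ at the origin.
The formal map $\chi$ lifts to a formal symplectomorphism along $\bbP^1$ that is the identity on $\bbP^1$.

{\it Step 2.} We take suspensions. Let $(a,p)$ be the coordinates on $T^*\bbC$.
For $\nu=0,1$ let $X_\nu$ be the quotient of $T^*\bbP^1\times T^*\bbC$ by the group $\bbZ^2$ generated by
$$
(v,a,p)\mapsto(v,a+1,p),\qquad (v,a,p)\mapsto(f_\nu(v),a+i,p).
$$
The image of $\bbP^1\times\bbC$ in either quotient is the same ruled surface $L$, and it is Lagrangian.
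The map $f_0$ is the cotangent lift of an automorphism of $\bbP^1$, so $X_0=T^*L$.
The map $\chi\times\mathrm{id}$ descends to a formal symplectomorphism from $\widehat X_1$ to $\widehat X_0$.

{\it Step 3.} We compare the holomorphic functions on the two germs.
A formal function on $\widehat X_0$ is a sum of terms $c(a)x^jy^lp^m$, where $c$ is entire,
$c(a+1)=c(a)$ and $\lambda^{j-l}c(a+i)=c(a)$. Such a function $c$ is bounded, hence constant, and it vanishes unless $j=l$.
So the formal functions on $\widehat X_0$ are the series in $xy$ and $p$. Those on $\widehat X_1$ are
the series in $q=x(y+k(x))$ and $p$.

Let $\sum_m F_m(q)p^m$ be a holomorphic function near $L$ in $X_1$. Each $F_m(q)$ is a convergent series in $(x,y)$.
If $F_m$ is not constant, then $F_m(q)-F_m(0)$ is a non-zero convergent series that vanishes on the formal curve $y=-k(x)$.
By the Newton--Puiseux theorem $k$ must converge, which is false. Hence all holomorphic functions near $L$ in $X_1$
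depend only on $p$, and any two of them have proportional differentials. On $X_0$ we have $d(xy)\wedge dp\not\equiv0$.
So the germs are not biholomorphic, and we can take $X=X_1$.

For $n>2$ multiply both manifolds by the cotangent bundle of an abelian variety of dimension $n-2$.
The same argument applies with $p\in\bbC^{n-1}$.
\end{proof}

\end{document}
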